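# All gaps are open for generic analytic one-frequency Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency, a generic real-analytic potential has all the spectral gaps allowed by gap labelling. No condition is imposed on the size of the potential or on its acceleration. The same holds in $C^r$ and $C^\infty$.

## 1. Introduction

Fix an irrational $\alpha$. For a continuous $v:\mathbb T=\mathbb R/\mathbb Z\to\mathbb R$, let
$$(H_v(x)\psi)_l=\psi_{l+1}+\psi_{l-1}+v(x+l\alpha)\psi_l ,$$
with spectrum $\Sigma_v$ and integrated density of states $N_v$. On each bounded gap of $\Sigma_v$, $N_v$ equals a fractional part $\{k\alpha\}$ with $k\neq0$. We say that *gap $k$ is open* if this value occurs on a gap.

**Theorem 1.** *Let $\alpha$ be irrational, $v$ real analytic, $k\in\mathbb Z\setminus\{0\}$ and $h,\varepsilon>0$. There is a real trigonometric polynomial $w$ with $\sum_j|\hat w_j|e^{h|j|}<\varepsilon$ such that gap $k$ of $H_{v+w}$ is open.*

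An open gap persists under uniformly small perturbations, so Baire's theorem gives the following.

**Corollary 2.** *Let $X$ be $C^r(\mathbb T,\mathbb R)$ with $r\in\mathbb N\cup\{\infty\}$, or the Banach space of real functions with a bounded holomorphic extension to a given strip. For every irrational $\alpha$, each gap is open on an open dense subset of $X$. Hence a residual set of $v\in X$ has all gaps open, and in particular Cantor spectrum.*

### Previous results

- Avila, Bochi and Damanik [ABD] proved Corollary 2 in $C^0$.
- In the analytic class, generic gap opening was known for small potentials and Diophantine frequencies [E, PS, P2, AJ]. Li, Damanik and Zhou [LDZ] proved a CMV version.
- All gaps are open for the almost Mathieu operator [AYZ, BF]. Gaps are also open at noncritical Type I energies [LXZ, Ge], which in the supercritical regime means acceleration one. However, Type I operators are not dense [LWWZ].
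- Where the Lyapunov exponent is positive, the spectrum is nowhere dense [GS, GJY, HSY]. These results do not open a gap with a prescribed label.
- For Diophantine $\alpha$, the analytic potentials with infinitely many collapsed gaps form a non-shy set [LWWZ]. So "residual" in Corollary 2 cannot be replaced by "prevalent".

Theorem 1 removes the smallness, arithmetic and acceleration hypotheses together. Its proof includes a quantitative almost reducibility theorem in $\mathrm{GL}(n,\mathbb C)$ for all frequencies (Theorem 3). Almost reducibility was known for subcritical $\mathrm{SL}(2,\mathbb R)$ cocycles [A2] and for the unitary cocycles of [GJY].

### Method

We use the idea of [LDZ], which goes back to Moser and to [MP, PS]. One places the cocycle at a collapsed gap in an analytic family, reduces it with a counterterm, and shows that the potential moves the counterterm transversally. In [LDZ], transversality comes from a Fourier coefficient at zero coupling. Here we prove it at arbitrary coupling, for a cocycle of dimension $2m$. We then use the counterterm to create $m$ simultaneous resonances whose orders add up to the required label.

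Several other ideas are borrowed. The finite-dimensional centre of the dual operator is due to Ge–Jitomirskaya–You–Zhou and Ge–Jitomirskaya, and its description by weighted spaces to Li–Wang–You–Zhou; see the accounts in [GJY, LWWZ]. The Wronskian argument comes from [P1, GJY], the use of minimal acceleration from [GJY, HSY], and the pairing of modes of opposite sign from [GS, GJY]. Section 4.3 follows [JM] in spirit, and the KAM scheme is modelled on [AFK, HY].

Apart from classical facts, the only results used without proof are (G1)–(G3) in Section 4.1.

## 2. Conventions and three lemmas

Write $e(x)=e^{2\pi ix}$ and $\omega=e(\alpha)$. Let $\|x\|_{\mathbb T}$ be the distance to $\mathbb Z$, and let $\equiv$ denote equality mod 1. Put $\|f\|_s=\sum_l|\hat f_l|e^{s|l|}$, where $|\cdot|$ is the sum of the moduli of the entries. We decrease $s>0$ finitely many times without comment, so this norm is interchangeable with the supremum on a strip.

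A cocycle $C:\mathbb T\to \mathrm{GL}(n,\mathbb C)$ over $\theta\mapsto\theta+\alpha$ has iterates $C^{(j)}$ and conjugates $C^B=B(\cdot+\alpha)^{-1}CB$. It is *hyperbolic* if it has an exponential dichotomy $E^u\oplus E^s$. For $J=\operatorname{diag}(I_{m_+},-I_{m_-})$, a loop $B$ is *$J$-unitary* if $B^*JB=J$ on $\mathbb T$.

**Asymptotic language.** Let $q$ run through an infinite sequence of continued fraction denominators of $\alpha$. Thus $\|l\alpha\|_{\mathbb T}>1/(2q)$ for $0<|l|<q$. All limits, and the phrase "for large $q$", refer to a fixed nonprincipal ultrafilter on this sequence.

A quantity depending on $q$ is *moderate* if its norm is at most $e^{o(q)}$. It is *negligible*, written $\approx0$, if its norm is at most $e^{-cq}$ for some $c>0$. A non-negligible number has a moderate inverse. Hence moderate numbers modulo negligible ones form an algebraically closed field $\mathbb K$. We use three facts repeatedly.

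- A bound of either type that holds for every sequence of parameters holds uniformly: take the worst parameter for each $q$.
- A moderate function that is negligible on a horizontal segment of fixed length, in a smaller strip, is negligible. This is the two-constants theorem.
- The modes $|l|>\epsilon q$ of a moderate function are negligible. A non-negligible moderate function has a non-negligible Fourier coefficient with $l=o(q)$.

**Lemma 2.1.** *Fix $\epsilon>0$. If $I$ is an interval of integers with $\epsilon q\le|I|\le q$, and $|\zeta|\to1$, then*
$$\sum_{l\in I}\log\max(|\zeta-\omega^l|,q^{-2})=o(q).$$
*A moderate function that is negligible at the points $\theta_0+l\alpha$, $0\le l<q$, of a smaller strip is negligible.*

*Proof.* With $q^{-2}$ replaced by a fixed small $\eta$, the sum is $O(\eta q)+o(q)$, by equidistribution and $\int\log|1-e(x)|\,dx=0$. The points $\omega^l$ are $1/q$-separated, so the replacement costs $O(q\eta\log\eta^{-1}+\log q)$. Let $\eta\to0$.

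For the second claim, truncate to $|l|<q/2$ and interpolate on the line $\Im\theta=\Im\theta_0$. The Lagrange polynomials are moderate by the first claim. ∎

**Lemma 2.2.** *Let $\Lambda$ be constant with $\Lambda^{\pm1}$ moderate, and let $\sup_{\mathbb T}|C-\Lambda|\le e^{-cq}$. There is $\kappa=\kappa(c,n)>0$ with the following property. If the circle $|\zeta|=R\in[\frac12,2]$ has distance at least $e^{-\kappa q}$ from the spectrum of $\Lambda$, then $C/R$ is hyperbolic, with bundles $e^{-cq/2}$-close to those of $\Lambda/R$.*

*Proof.* By Cramer's rule, the resolvent of $\Lambda$ is at most $e^{n\kappa q+o(q)}$ within $\frac12e^{-\kappa q}$ of the circle. So $\Lambda/R$ has a dichotomy with this constant and with rate $\gtrsim e^{-\kappa q}$. Apply the roughness theorem for exponential dichotomies, whose bounds are polynomial in the constant and the inverse rate. ∎

**Lemma 2.3** (cf. [HY]). *Let $\mathcal I$ be a set of modes $(a,b,l)$, meaning matrix entry $(a,b)$ and frequency $l$. Suppose that $\mathcal LY=\Lambda^{-1}Y(\cdot+\alpha)\Lambda-Y$ is an automorphism of the space of functions with modes in $\mathcal I$. Suppose also that $\|\mathcal L^{-1}\|\le R$ and $|\Lambda^{\pm1}|\le A$, where $R,A\ge1$.*

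*If $R^2A^4\|f\|_s$ is small, there is $Y$ with $\|Y\|_s\le2R\|f\|_s$ such that $(\Lambda e^f)^{e^Y}=\Lambda e^g$. Here $g$ has no modes in $\mathcal I$, and it differs from the part of $f$ outside $\mathcal I$ by $O(R^2A^4\|f\|_s^2)$.*

*Both $Y$ and $g$ are holomorphic in $(\Lambda,f)$. They are $\mathfrak u(J)$-valued if $f$ is, $\Lambda$ is $J$-unitary, and $\mathcal I$ is invariant under $(a,b,l)\mapsto(b,a,-l)$.*

*Proof.* We have $g=f-\mathcal LY+\mathcal R$, with $\mathcal R=O((A^2\|Y\|_s+\|f\|_s)^2)$ holomorphic. The map $Y\mapsto\mathcal L^{-1}\mathrm{pr}_{\mathcal I}(f+\mathcal R)$ is a contraction of the stated ball. Under the last hypothesis it preserves $\mathfrak u(J)$-valued functions. ∎

## 3. Almost reducibility

Call the eigenvalues of $\Lambda$ *separated* if, for some $\epsilon>0$, the number $\min_{|l|\le\epsilon q}|\lambda-\omega^l\lambda'|$ is non-negligible whenever $\lambda\not\approx\lambda'$.

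**Theorem 3.** *Suppose $\|C^{(j)}\|_s\le e^{o(|j|)}$ as $|j|\to\infty$. Then there are a loop $B$ and a constant $\Lambda$, with $B^{\pm1}$ and $\Lambda^{\pm1}$ moderate, such that $C^B\approx\Lambda$. The eigenvalues of $\Lambda$ are separated and have moduli $\approx1$. If $C$ is $J$-unitary, then $B$ and $\Lambda$ can be taken $J$-unitary.*

*Proof.* Let $Tf=(Cf)(\cdot-\alpha)$ act on $\mathbb C^n$-valued functions. On Fourier coefficients, $T$ is convolution with $\hat C$ followed by multiplication by $\omega^{-l}$.

**Step 1: an annihilating polynomial.** Define $T_q$ on $\ell^1(\mathbb Z/q,\mathbb C^n)$ in the same way, using representatives $l\in(-q/2,q/2]$. Define $T_q^\circ$ with the convergent $p/q$ in place of $\alpha$. Then $\|T_q-T_q^\circ\|\to0$.

For fixed $j\in\mathbb Z$ it follows that $\lim\|T_q^j\|\le\|C^{(j)}\|_0$. By submultiplicativity, for every $\epsilon>0$ we have $\|T_q^j\|\le K_\epsilon e^{\epsilon|j|}$ for all $j$ and large $q$. Also, $T_q^\circ$ is similar to $e(p/q)T_q^\circ$, so $\operatorname{tr}T_q^j=o(q)$ for fixed $j\ne0$.

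Thus the $nq$ zeros of $P(z)=\det(z-T_q)$ approach the unit circle and equidistribute on it. Consequently $P$ has moderate coefficients. Moreover, $1/P$ is moderate outside an annulus $\mathsf A=\{\big||z|-1\big|<\epsilon_q\}$, with $\epsilon_q\to0$ slowly enough.

Let $\pi$ denote periodization of the Fourier coefficients. Then $\|T_q\pi f-\pi Tf\|\le2e^{-sq/2}\|Cf\|_s$ and $\|f\|_0\le\|\pi f\|+2e^{-sq/2}\|f\|_s$. Telescoping and $P(T_q)=0$ give
$$\|P(T)f\|_0\le e^{-sq/2+o(q)}\|f\|_s .$$
Take $f=e(l\theta)g$ with $g\in\mathbb C^n$ fixed, and put $P_l(z)=P(\omega^{-l}z)$. We obtain
$$P_l(T)g\approx0\qquad(0\le l\le q/4).\tag{3.1}$$

**Step 2: local choice of $l$.** Cover $\overline{\mathsf A}$ by the squares of a grid of mesh $q^{-2}/4$ whose lines stay $q^{-5}$ away from the zeros of all the $P_l$. We claim that each square $S$ has an index $l=l(S)$ such that $P_l$ has at most $8n$ zeros in $S$ and $1/P_l$ is moderate on $\partial S$.

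Let $\zeta$ be the centre of $S$. The discs of radius $q^{-2}$ about the points $\omega^{-l}\zeta$ are disjoint. So at least half of them contain at most $8n$ zeros of $P$. Put
$$F_l=\sum_{P(\lambda)=0}\log\max(|\omega^{-l}\zeta-\lambda|,q^{-2}).$$
Equidistribution gives $F_l\le o(q)$. By Lemma 2.1, the mean of $F_l$ over $l$ is $o(q)$. Hence $F_l\ge-o(q)$ for some $l$ in the good half.

Moving from $\zeta$ to $\partial S$ changes the contribution of the zeros outside the disc by $o(q)$, because only $o(q)$ zeros lie within distance $1/q$. The zeros inside the disc contribute a factor at least $q^{-40n}$. This proves the claim.

**Step 3: generalized eigenvectors.** The polynomial $R_l(z)=\frac{P_l(z)-P_l(T)}{z-T}g$ is moderate on the squares. By (3.1),
$$P_{l'}R_l-P_lR_{l'}=\frac{P_l(z)-P_l(T)}{z-T}P_{l'}(T)g-\frac{P_{l'}(z)-P_{l'}(T)}{z-T}P_l(T)g\approx0 .$$
Define the moderate functions $f_S=\frac1{2\pi i}\oint_{\partial S}R_l/P_l\,dz$, with $l=l(S)$. In $\sum_Sf_S$, shared edges cancel up to negligible errors. On the other edges we may replace $l$ by $0$. The residues of $R_0/P$ sum to $g$, so $\sum_Sf_S\approx g$.

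Let $\mu$ be the monic polynomial formed from the zeros of $P_l$ in $S$. Since $\oint\mu R_l/P_l=0$,
$$\mu(T)f_S=\frac1{2\pi i}\oint_{\partial S}\frac{\mu(T)-\mu(z)}{T-z}\Big(\frac{P_l(T)g}{P_l(z)}-g\Big)dz\approx0 .$$

Let $g$ run through a basis of $\mathbb C^n$. There are only polynomially many squares, so some $n$ of the vectors $f_S(0)$ have non-negligible determinant. Since $\deg\mu\le8n$, these $n$ functions generate a finite-dimensional $T$-invariant space over $\mathbb K$. Choose a basis $f_1,f_2,\dots$ of it in which $T$ is upper triangular. The values $f_\nu(0)$ span $\mathbb K^n$, and the diagonal entries have moduli tending to 1.

**Step 4: the conjugacy.** Call a moderate $F$ an *eigensection* if $(\wedge^jC)F\approx\lambda F(\cdot+\alpha)$ for some $j$ and some $\lambda$ with $|\lambda|\to1$. If an eigensection is negligible at one point, it is negligible along $q$ steps of the orbit. By Lemma 2.1 it is then negligible.

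Go through the $f_\nu$ in order, keeping some of them. Let $F$ be the wedge product of those kept before $f_\nu$. Inductively, $F$ is a non-negligible eigensection and $F\wedge f_{\nu'}\approx0$ for all $\nu'<\nu$. So $F\wedge f_\nu$ is an eigensection. Keep $f_\nu$ exactly when this is non-negligible.

Since the $f_\nu(0)$ span, $n$ functions are kept. Let $B$ have them as columns. Then $\det B$ is nowhere negligible, so $B^{-1}$ is moderate. Up to a negligible error, $C^B$ is upper triangular with constant diagonal $(\lambda_a)$.

Conjugate by $\operatorname{diag}(e(l_a\theta))$ with $l_a=o(q)$, so that $\lambda_a\approx\omega^l\lambda_b$ with $l=o(q)$ happens only for $l=0$. At most one $|l|\le q/4$ has $|\lambda_a-\omega^l\lambda_b|<1/(4q)$, so the $\lambda_a$ are now separated.

Conjugating by an elementary matrix with entry $y$ at $(a,b)$, $a<b$, adds $\lambda_ay-\lambda_by(\cdot+\alpha)$ to that entry. Otherwise it changes only entries farther from the diagonal. We can therefore remove all modes $0<|l|\le\epsilon q$, one superdiagonal at a time, with moderate $y$. This gives $C^B\approx\Lambda$. All Lyapunov exponents of $C$ vanish, so Lemma 2.2 forces $|\lambda_a|\approx1$.

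**Step 5: $J$-unitarity.** Let $C$ be $J$-unitary and put $K(\theta)=B(\bar\theta)^*JB(\theta)$. Then $\omega^l\Lambda^*\hat K_l\Lambda\approx\hat K_l$, so separation gives $K\approx\hat K_0$. Multiply $B$ by a constant matrix, moderate with moderate inverse, to get $\hat K_0=J$. Then multiply by $(JK)^{-1/2}\approx I$. Now $B$ is $J$-unitary, and we take $\Lambda=C^B(0)$. ∎

## 4. The cocycle at a collapsed gap

### 4.1. The standing assumption

We absorb the energy into the potential. Write $N(v)=N_v(0)$, and call a real $v$ *gapped* if $0\notin\Sigma_v$. Let $L(v,y)$ be the Lyapunov exponent of $A_v(\cdot+iy)$, where $A_v=\begin{pmatrix}-v&-1\\1&0\end{pmatrix}$. For real analytic $v$ we use the following facts from Avila's global theory [A1].

- **(G1)** $L(v,y)$ is continuous in $v$. As a function of $y$ it is even, convex and piecewise affine, with slopes in $2\pi\mathbb Z$.
- **(G2)** If $L(v,y)>0$ and $L(v,\cdot)$ is affine near $y$, then $A_v(\cdot+iy)$ is hyperbolic.
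- **(G3)** Typical potentials are acritical. In particular, for every $h$ there are real $w$ with $\|w\|_h$ arbitrarily small such that, for each real $E$, either $L(v+w-E,0)>0$ or $L(v+w-E,y)=0$ for all small $y$.

Suppose Theorem 1 fails for $v_*,k,h,\varepsilon$. Put
$$\mathcal U=\{v_*+w-E:\ w\text{ real},\ \|w\|_h<\varepsilon,\ E\in\mathbb R\},\qquad\mathcal M=\{v\in\mathcal U:N(v)=\{k\alpha\}\}.$$
Since open gaps persist and trigonometric polynomials are dense,
$$\text{no element of }\mathcal M\text{ is gapped.}\tag{H}$$
We will contradict (H). First choose $v_0\in\mathcal M$ as follows.

*Supercritical case: some $v\in\mathcal M$ has $L(v,0)>0$.* Among these, let $v_0$ minimize the right slope of $L(v,\cdot)$ at $0$. Choose $0<r<h/4$ so that $\|v_0\|_{4r}<\infty$ and $L(v_0,\cdot)$ is affine on $[0,3r/2\pi]$. By (G1) and minimality, $L(v,\cdot)$ is positive and affine on $[0,2r/2\pi]$ for all $v\in\mathcal M$ near $v_0$.

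*Subcritical case: otherwise.* By (G3), choose a nonconstant $v_0\in\mathcal M$ with $L(v_0,y)=0$ for small $y$.

### 4.2. Construction of the cocycle

Let $\mathcal A_t$ be the Banach algebra of series $\sum c_{jl}V^jU^l$, where $UV=\omega VU$, with norm $\sum|c_{jl}|e^{tj+s|l|}$. It acts on $\ell^2_t=\{u:(e^{-tj}u_j)\in\ell^2\}$ by
$$(Vu)_j=u_{j+1},\qquad (Uu)_j=e(-\theta-j\alpha)u_j .$$
Its trace $\tau=c_{00}$ is the $\theta$-average of the $(0,0)$ matrix entry. In each case we define an element $\mathcal H_v$ and a complex ball $\mathcal V$ about $v_0$.

In the subcritical case let $\mathcal H_v(\theta)=H_v(\theta)$. Let $\mathcal V$ be a $\|\cdot\|_s$-ball large enough to contain a gapped potential. For large $r$, a Neumann series inverts $\mathcal H_v$ in $\mathcal A_{\pm r}$.

In the supercritical case let $\mathcal H_v=\sum\hat v_jV^j+U+U^{-1}$. This is the Aubry dual, which has the same spectrum and density of states as $H_v$. It becomes $H_v(x)$ when $U$ is represented by the shift and $V$ by multiplication by $e(x+l\alpha)$.

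For $v\in\mathcal M$ near $v_0$, (G2) gives a Green's function of $H_v(x)$ that is holomorphic in $0<2\pi|\Im x|<2r$. If $2s<L(v,0)$, it is $O(e^{-2s|l-l'|})$, locally uniformly in $x$. Its Fourier series inverts $\mathcal H_v$ in $\mathcal A_t$ for $0<|t|<2r$, and depends only on the sign of $t$. Let $\mathcal V$ be a small $\|\cdot\|_{2r}$-ball on which $\mathcal H_v$ remains invertible in $\mathcal A_{\pm r}$.

In both cases call the inverses $G^\pm\in\mathcal A_{\pm r}$. For real $v$ we have $(G^+)^*=G^-$. Put
$$\mathcal Y=\ell^2_r+\ell^2_{-r},\qquad\mathcal Y'=\ell^2_r\cap\ell^2_{-r},\qquad\mathcal E_v(\theta)=\ker\mathcal H_v(\theta)\subset\mathcal Y.$$
Let $\mathbf 1_+$ and $\mathbf 1_0$ be the projections to $j\ge0$ and $j=0$. The commutator $\Gamma=[\mathcal H,\mathbf 1_+]$ is compact from $\mathcal Y$ to $\mathcal Y'$ and independent of $\theta$. For $u\in\mathcal E$ we have $\mathbf 1_+u=G^+\Gamma u$ and $u-\mathbf 1_+u=-G^-\Gamma u$. Therefore
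$$\Pi=(G^+-G^-)\Gamma\tag{4.1}$$
is a compact projection onto $\mathcal E$, holomorphic in $(v,\theta)$. Let $n$ be its rank. The shift $V$ maps $\mathcal E(\theta)$ onto $\mathcal E(\theta+\alpha)$.

For real $v$ and $\theta$, the Hermitian form $\mathcal J(u)=\langle u,i\Gamma u\rangle$ is nondegenerate on $\mathcal E$. Indeed, pairing $\Gamma u$ with the $j$th column of $G^+-G^-$ gives $-u_j$. The identity $V^{-1}\Gamma V=\Gamma-[\mathcal H,\mathbf 1_0]$ gives
$$\mathcal J(Vu)-\mathcal J(u)=2\eta|u_0|^2\qquad(u\in\mathcal E_{v+i\eta}(\theta),\ \eta\in\mathbb R).\tag{4.2}$$

Choose a holomorphic frame $\Phi_v(\theta):\mathbb C^n\to\mathcal E_v(\theta)$ in which $\mathcal J=J$ for real $v,\theta$.

- In the subcritical case use a fixed linear function of $(u_0,u_{-1})$ as coordinates. Then $m_\pm=1$.
- In the supercritical case, complex bundles over $\mathbb T$ are trivial, so there is a continuous such frame at $v_0$. Approximate it by a trigonometric polynomial and apply $\Pi$. Then multiply by $(JK)^{-1/2}$, where $K$ is the holomorphic extension of the Gram matrix. Shrink $s$ and $\mathcal V$ as needed. We may also assume that a fixed finite set of rows of $\Phi_v(0)$ has rank $n$, uniformly on $\mathcal V$.

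Define $C_v$ by $V\Phi_v(\theta)=\Phi_v(\theta+\alpha)C_v(\theta)$. It is holomorphic in $v$, and $J$-unitary for real $v$. Moreover,
$$\|C_v^{(j)}\|_s\le e^{o(|j|)}\tag{4.3}$$
holds for $v=v_0$ and, in the supercritical case, for all $v\in\mathcal M$ near $v_0$. In that case (4.3) follows from (4.1), since $G^\pm\in\mathcal A_{\pm t}$ for all small $t>0$. In the subcritical case $C_v$ is a fixed conjugate of $A_v$, and (4.3) follows from unique ergodicity.

### 4.3. The rotation number

Call a hyperbolic cocycle *admissible* if $E^u$ is a graph over the first $m_+$ coordinates and $E^s$ is a graph over the last $m_-$. The *slopes* are the Euclidean operator norms of the graph maps. Let $D^u,D^s$ be the determinants of $C$ on $E^u,E^s$ in these coordinates. Using a continuous branch of the argument, set
$$\rho(C)=\frac1{2\pi}\int_0^1\arg(D^u/D^s)\,d\theta\pmod 1.$$
For a $J$-unitary loop $B$ with diagonal blocks $B_{\pm\pm}$, put $d(B)=\deg\det B_{++}-\deg\det B_{--}$. This is an additive homotopy invariant.

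**Lemma 4.1.** *(a) A hyperbolic $J$-unitary cocycle is admissible, with slopes 1, and $\rho\in\alpha\mathbb Z$. If it is homotopic to a constant through such cocycles, then $\rho\equiv0$.*

*(b) Let $C$ be admissible with slopes at most $1+\epsilon$. Let $B$ be $J$-unitary with $\epsilon\sup|B|^2$ small. Then $C^B$ is admissible, with slopes $\le1+O(\epsilon\sup|B|^2)$, and $\rho(C)\equiv\rho(C^B)+\alpha\,d(B)$.*

*Proof.* For a nonvanishing scalar loop $b$, we have $\frac1{2\pi}\int_0^1\arg\frac{b(\theta+\alpha)}{b(\theta)}d\theta\equiv\alpha\deg b$.

(a) The two bundles are isotropic and complementary, hence graphs of unitary maps. For their graph frames, $b=\det(\Psi^{s*}J\Psi^u)$ is nonzero and satisfies $b(\theta)=\overline{D^s}D^u\,b(\theta+\alpha)$. So $\rho\equiv-\alpha\deg b$.

(b) The slope bound holds because $B$ preserves $J$. Put $K=B^{-1}$, and let $Z$ be the graph map of $E^u$. The top block of $K\binom IZ$ is $K_{++}(I+K_{++}^{-1}K_{+-}Z)$. Since $\|K_{++}^{-1}K_{+-}\|^2=1-\|K_{++}\|^{-2}$, the second factor is invertible and its determinant has degree zero. So conjugation multiplies $D^u$ by $b(\theta+\alpha)/b(\theta)$, with $\deg b=\deg\det K_{++}$. Argue in the same way for $E^s$. ∎

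For real $v$ and $\eta>0$, put $N^\eta(v)=\frac1\pi\int\arg(E+i\eta)\,dN_v(E)=\frac1\pi\Im\,\tau(\log\mathcal H_{v+i\eta})$.

**Proposition 4.2.** *There is a constant $c_0$ such that the following hold for real $v\in\mathcal V$ and small $\eta>0$.*

1. *$C_{v+i\eta}$ is admissible, with slopes $\le1+O(\eta)$. Its Lyapunov exponents have moduli $\gtrsim\eta$.*
2. *$N^\eta(v)\equiv c_0+\rho(C_{v+i\eta})+O(\eta)$.*
3. *$v$ is gapped if and only if $C_v$ is hyperbolic. In that case $N(v)\equiv c_0+\rho(C_v)$, and $c_0\equiv k_0\alpha$ for an integer $k_0$.*
4. *$m_+=m_-=:m\ge1$.*

*Proof.* Suppose $\mathcal H=\mathcal H_{v+i\eta}$ has an inverse $G^0$ on $\ell^2$, so that $\eta>0$ or $v$ is gapped. Let $E^s,E^u\subset\mathcal E$ consist of the solutions that are square summable at $+\infty$ and at $-\infty$, respectively. These spaces meet trivially. The operators $G^s=G^0-G^-$ and $G^u=G^+-G^0$ map $\mathcal Y'$ into them. By (4.1), $\mathcal E=E^s\oplus E^u$, with projections $G^s\Gamma$ and $G^u\Gamma$.

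The Combes–Thomas estimate gives hyperbolicity, with rate $\gtrsim\eta$. By (4.2), $\mathcal J\ge0$ on $E^u$ and $\mathcal J\le0$ on $E^s$. In the frame $\Phi_{v+i\eta}$ the form is $J+O(\eta)$. This proves (1).

Now vary $(v,\eta)$ along a line, and denote derivatives by a dot. For $\bullet\in\{u,s\}$, let $\Psi$ be the graph frame of $E^\bullet$, viewed as a matrix of solutions. Write $V\Psi(\theta)=\Psi(\theta+\alpha)M(\theta)$ and $G^\bullet=\Psi\Xi$. Then
$$\Xi\mathcal H=0,\qquad\Xi\Gamma\Psi=I,\qquad\Xi(\theta+\alpha)=M\Xi V^{-1},\qquad\mathcal H\dot\Psi=-\dot{\mathcal H}\Psi.$$
So $b=\operatorname{tr}\Xi\Gamma\dot\Psi$ satisfies
$$b(\theta+\alpha)-b(\theta)=-\operatorname{tr}\Xi[\mathcal H,\mathbf 1_0]\dot\Psi-\operatorname{tr}\dot MM^{-1}=-(\dot{\mathcal H}G^\bullet)_{00}-\dot D^\bullet/D^\bullet .$$
Integrating gives $\int\dot D^\bullet/D^\bullet=-\tau(\dot{\mathcal H}G^\bullet)$. Since $\dot N^\eta=\frac1\pi\Im\tau(\dot{\mathcal H}G^0)$, we get
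$$\dot N^\eta-\dot\rho=\tfrac1{2\pi}\Im\,\tau\big(\dot{\mathcal H}(G^++G^-)\big).$$
The right side is bounded. In real directions it is $O(\eta)$, because $(G^+)^*=G^-$ at $\eta=0$. This proves (2).

If $C_v$ is hyperbolic, then so is $C_{v-E}$ for small $E$. Hence $\mathcal H_v-E$ has no nonzero polynomially bounded solution. Energies with such solutions are dense in the spectrum, so $v$ is gapped. The converse was shown above. The rest of (3) follows by letting $\eta\to0$ and using gap labelling and Lemma 4.1(a).

For (4), only the supercritical case needs proof. The map $u_j\mapsto e(-jy)u_j$ sends solutions for $v$ to solutions for $v(\cdot+y)$. It changes $\rho$ by $-(m_+-m_-)y$, while $N^\eta$ is unchanged. So (2) forces $m_+=m_-$. Finally, $n>0$ because $v_0$ is not gapped. ∎

## 5. A normal form, and the subcritical case

Apply Theorem 3 to $C_{v_0}$, obtaining $B$ and $\Lambda$. The functions $\det B_{\pm\pm}$ are moderate on a strip and have modulus at least 1 on $\mathbb T$. By Jensen's formula,
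$$d:=d(B)=o(q).$$

Write $C_v^B=\Lambda e^{f_v}$ and apply Lemma 2.3 to all modes with $0<|l|\le\epsilon q$. Separation makes $\mathcal L^{-1}$ moderate. We obtain a non-negligible radius $\gamma\to0$ and holomorphic families $B_v,\Lambda_v$ with
$$C_v^{B_v}\approx\Lambda_v\quad\text{uniformly for }\|v-v_0\|_h<\gamma .\tag{5.1}$$
We have $\Lambda_{v_0}\approx\Lambda$. For real $v$, both $B_v$ and $\Lambda_v$ are $J$-unitary, and $d(B_v)=d$. After decreasing $\gamma$, the eigenvalues of $\Lambda_v$ have moduli tending to 1. By Cauchy's estimate, the $v$-derivatives of $B_v$ and $\Lambda_v$ are moderate.

**Lemma 5.1.** *Let $\eta=e^{-\kappa_0q}$, with $\kappa_0>0$ small and fixed. Let $v$ be real with $\|v-v_0\|_h<\gamma/2$. The eigenvalues $\zeta_a$ of $\Lambda_{v+i\eta}$ are negligibly close to those of $\Lambda_v$. They lie off the unit circle, $m$ on each side. With $\sigma_a=\operatorname{sign}\log|\zeta_a|$,*
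$$N(v)\equiv c_0+d\alpha+\frac1{2\pi}\sum_a\sigma_a\arg\zeta_a+\text{(uniformly negligible)}.\tag{5.2}$$

*Proof.* The first assertion is the Hölder continuity of the roots of a polynomial. Suppose some $\zeta_a$ is within $\eta^2$ of the unit circle. Apply Lemma 2.2 to two circles of radii $1\pm O(\eta^2)$ that have $\zeta_a$ between them and stay $\eta^2$ away from the spectrum. This yields a Lyapunov exponent $O(\eta^2)$, contrary to Proposition 4.2(1).

So Lemma 2.2 applies to the unit circle. The bundles of the conjugated cocycle (5.1) at $v+i\eta$ are therefore negligibly close to those of $\Lambda_{v+i\eta}$. Apply Lemma 4.1(b) to $B_v$, and note that $B_v^{-1}B_{v+i\eta}\approx I$. With Proposition 4.2(2), this gives (5.2) for $N^\eta(v)$.

The signs $\sigma_a$ are constant along continuous branches of eigenvalues. Hence $N^\eta(v\pm\sqrt\eta)\approx N^\eta(v)$. Conclude with the elementary inequalities
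$$N^\eta(v+\sqrt\eta)-\sqrt\eta\le N(v)\le N^\eta(v-\sqrt\eta)+\sqrt\eta .\qquad∎$$

**Lemma 5.2.** *(a) For small $\kappa>0$, there is no real $v$ with $\|v-v_0\|_h\approx0$ such that the spectrum of $\Lambda_v$ has distance at least $e^{-\kappa q}$ from the unit circle.*

*(b) If $m=1$ and $c_0\equiv k_0\alpha$, then the two eigenvalues of $\Lambda$ coincide in $\mathbb K$.*

*Proof.* (a) Suppose such a $v$ exists. By Lemma 2.2, $C_v^{B_v}$ is homotopic to $\Lambda_v$ through hyperbolic $J$-unitary cocycles. By Lemma 4.1 and Proposition 4.2(3), $v$ is gapped and $N(v)\equiv(k_0+d)\alpha$.

Formula (5.2) along the segment from $v_0$ to $v$ gives $N(v)\approx N(v_0)$. So $\|(k-k_0-d)\alpha\|_{\mathbb T}\approx0$. Since $k_0$ does not depend on $q$, we have $|k-k_0-d|<q$, and hence $k=k_0+d$. Thus $v\in\mathcal M$, contradicting (H).

(b) By (5.2), the ratio of the eigenvalues is $\approx\omega^{\pm(k-k_0-d)}$. Now use separation. ∎

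**Proof of Theorem 1 in the subcritical case.** Here $m=1$ and $\mathcal V$ contains a gapped potential. So Lemma 5.2(b) gives $\Lambda\approx\lambda(I+X_0)$, with $X_0$ nilpotent over $\mathbb K$.

We have $C_{v_0+w}=C_{v_0}(I+wX_1)$, where $X_1\in\mathfrak{su}(1,1)$ equals $\begin{pmatrix}0&0\\1&0\end{pmatrix}$ in the coordinates of $A_v$. Let $w$ be real and moderate, and let $t=\pm e^{-\kappa q}$ with $\kappa$ small. Lemma 2.3 gives
$$\Lambda_{v_0+tw}=\Lambda(I+tM(w))+O(t^2e^{o(q)}),\qquad M(w)=\int wB^{-1}X_1B\,d\theta\in\mathfrak{su}(1,1).$$

We claim that if $X\ne0$ is traceless over $\mathbb K$ and commutes with $\Lambda$, then $\operatorname{tr}XM(w)\not\approx0$ for some such $w$. In the coordinates of $A_v$, write $Y=BXB^{-1}=\begin{pmatrix}a&b\\c&-a\end{pmatrix}$. Then $\operatorname{tr}XM(w)=\int wb$. The relation $Y(\cdot+\alpha)\approx A_{v_0}YA_{v_0}^{-1}$ gives
$$c(\cdot+\alpha)\approx-b,\qquad b(\cdot+\alpha)\approx v_0^2b-2v_0a-c .$$
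If $b\approx0$, then $c\approx0$ and $v_0a\approx0$. Since $v_0$ is not identically zero, this gives $a\approx0$ and $X=0$. Hence $b$ has a non-negligible Fourier coefficient of index $l=o(q)$. One of $w=\cos2\pi l\theta$ and $w=\sin2\pi l\theta$ proves the claim.

If $X_0\ne0$, apply the claim to $X=X_0$. The eigenvalues of $\Lambda_{v_0+tw}$ are
$$\lambda\big(1\pm(1+o(1))\sqrt{t\operatorname{tr}X_0M(w)}\big).$$
Choose the sign of $t$ so that the radicand has nonnegative real part.

If $X_0=0$, the claim shows that the $M(w)$ span $\mathfrak{sl}(2,\mathbb K)$. So a real moderate combination has $M(w)=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. The eigenvalues are then $\lambda(1\pm t+o(t))$.

For small $\kappa$, both outcomes contradict Lemma 5.2(a). ∎

## 6. Transversality in the supercritical case

From now on we are in the supercritical case. Write $\tilde v(\zeta)=\sum\hat v_j\zeta^j$. The next lemma holds for any sequence of denominators.

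**Lemma 6.1.** *Let $v\in\mathcal V$ depend on $q$. Suppose $C_v^{B'}\approx\Lambda'$, where $B'^{\pm1}$ and $\Lambda'^{\pm1}$ are moderate and the eigenvalues of the constant $\Lambda'$ have moduli tending to 1. Let $\psi=\sum\psi_le(l\theta)$ be row $0$ of $\Phi_vB'$. Then*
$$\psi_{l+1}+\psi_{l-1}+\psi_l\,\tilde v(\omega^l\Lambda')\approx0\quad\text{in }\ell^1 .\tag{6.1}$$
*Over $\mathbb K$, every eigenvector $\xi$ of $\Lambda'$ has $\psi\xi\not\approx0$, and every eigenspace is one-dimensional.*

*Proof.* Row $j$ of $\Phi_vB'$ is $\psi(\theta+j\alpha)(C_v^{B'})^{(j)}(\theta)$. The iterate here is at most $e^{o(q)+r|j|}$, and $|\Lambda'^j|\le e^{o(q)+r|j|/2}$. By telescoping, the two differ by a negligible multiple of $e^{r|j|}$. So $\mathcal H_v\Phi_v=0$ gives
$$\sum_j\hat v_j\psi(\theta+j\alpha)\Lambda'^j+2\cos(2\pi\theta)\psi(\theta)\approx0,$$
which is (6.1). If $\psi\xi\approx0$ for an eigenvector $\xi$, then each fixed row of $\Phi_v(0)B'(0)\xi$ is negligible. This forces $\xi=0$.

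For $\xi$ in the eigenspace of $\lambda$, the sequence $\phi_l=\psi_l\xi$ decays and solves $\phi_{l+1}+\phi_{l-1}+\tilde v(\omega^l\lambda)\phi_l\approx0$. Summing from infinity shows that two such sequences have negligible Wronskian. If the eigenspace had dimension at least two, some $\xi\neq0$ would therefore have $\phi_0\approx\phi_1\approx0$. The recursion then gives $|\phi_l|\le K^{|l|}e^{-cq}$ with $K$ fixed. Together with $|\phi_l|\le e^{o(q)-s|l|}$, this yields $\psi\xi\approx0$, a contradiction. ∎

Let $\chi_v(\zeta)=\det(\zeta-\Lambda_v)$. Write $\chi_{v_0}\approx\prod_a(\zeta-\lambda_a)^{\mu_a}$, where $|\lambda_a|=1$ and the $\lambda_a$ are distinct in $\mathbb K$.

**Proposition 6.2.** *On a ball of non-negligible radius about $\chi_{v_0}$, in the space of monic polynomials of degree $n$, there is a holomorphic map $\chi\mapsto v(\chi)$ into $\{\|v-v_0\|_h<\gamma/2\}$ such that $v(\chi_{v_0})=v_0$ and $\chi_{v(\chi)}=\chi$. If the roots of $\chi$ are invariant under $\zeta\mapsto1/\bar\zeta$, then $v(\chi)$ is real.*

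*Proof.* By Lemma 6.1, $\operatorname{adj}(\lambda_a-\Lambda)\neq0$ over $\mathbb K$. Choose $\xi_0$ outside the kernels of these matrices. With $\psi$ associated to (5.1), put
$$p_l(\zeta)=\psi_l\operatorname{adj}(\zeta-\Lambda_v)\xi_0,\qquad g_l(\zeta)=\psi_l\,\frac{\tilde v(\omega^l\zeta)-\tilde v(\omega^l\Lambda_v)}{\zeta-\Lambda_v}\,\xi_0 .$$
These are holomorphic in $v$ and in $|\log|\zeta||<r$, and they are bounded by $e^{o(q)-s|l|}$. By (6.1),
$$p_{l+1}+p_{l-1}+\tilde v(\omega^l\zeta)p_l\approx\chi_vg_l .$$
Differentiate at $v_0$ in a direction $w$. By Cauchy's estimate, the error is a negligible multiple of $\|w\|_h$. Multiply by $p_l$ and sum over $l$. The difference operator is symmetric, so
$$S_w(\zeta):=\sum_l\tilde w(\omega^l\zeta)p_l(\zeta)^2\approx\dot\chi\sum_lp_lg_l+\chi_{v_0}\sum_l(p_l\dot g_l-\dot p_lg_l).$$
Let $\operatorname{jet}F\in\mathbb C^n$ list the derivatives of $F$ of order less than $\mu_a$ at each $\lambda_a$. Then
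$$\operatorname{jet}S_w\approx\mathsf M\operatorname{jet}\dot\chi ,\tag{6.2}$$
where $\mathsf M$ is a moderate matrix independent of $w$.

We show that $w\mapsto\operatorname{jet}S_w$ has a moderate right inverse. By Lemma 6.1 there are $l_a=o(q)$ with $p_{l_a}(\lambda_a)\not\approx0$. For small fixed $\epsilon>0$ and $0\le\nu<\mu_a$, take
$$\tilde w(\zeta)=(\zeta-\omega^{l_a}\lambda_a)^\nu\prod_{|l|\le\epsilon q,\ (b,l)\ne(a,l_a)}(\zeta-\omega^l\lambda_b)^n .$$
By Lemma 2.1, $\tilde w$ is moderate on the unit circle. So are its first $n$ derivatives, and $\|w\|_h\le e^{3n^2h\epsilon q}$. By Lemma 2.1 and separation, the product is non-negligible at $\omega^{l_a}\lambda_a$.

In $\operatorname{jet}S_w$, the terms with $|l|>\epsilon q$ are negligible. The other terms vanish, except the term $l=l_a$ at $\lambda_a$. That term has order exactly $\nu$, with a non-negligible leading coefficient. So these $n$ choices of $w$ give an invertible triangular matrix over $\mathbb K$. The least norm of a right inverse is thus at most $e^{O(\epsilon q)}$ for every $\epsilon$, and hence is moderate.

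By (6.2), $w\mapsto\dot\chi$ also has a moderate right inverse. Taking real and imaginary parts, we find real unit vectors $w_1,\dots,w_n$ such that $t\mapsto\chi_{v_0+\sum t_\nu w_\nu}$ has non-negligible Jacobian at $0$. By the inverse function theorem, this map is injective on a ball about $0$ whose image contains a ball of non-negligible radius.

For real $t$, the roots are invariant under $\zeta\mapsto1/\bar\zeta$. So the map intertwines complex conjugation with this reflection. Injectivity now gives the reality statement. ∎

**Lemma 6.3.** *All $\mu_a$ equal 1.*

*Proof.* Let $\delta=e^{-\kappa q}$, with $\kappa$ so small that the negligible errors in Lemma 5.1 and in the choice of the $\lambda_a$ are $o(\delta)$. Replace each root $\lambda_a$ by $\lfloor\mu_a/2\rfloor$ pairs $\lambda_ae^{\pm\delta}$, together with one copy of $\lambda_a$ if $\mu_a$ is odd. Proposition 6.2 realizes this polynomial by a real $v\approx v_0$. By Lemma 5.2(a), some multiplicity is odd, say $\mu_1$.

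Now move the single root $\lambda_1$ to $\lambda_1e(t)$, with $|t|\le\delta$, obtaining real potentials $v^t$. In (5.2), the sum of the signs in each cluster of roots is the same for $v^t$ as for $v_0$. The moving root stays at distance $\gtrsim\delta$ from the others, so it has a constant sign $\sigma$. Therefore
$$N(v^t)=N(v_0)+\sigma t+o(\delta).$$
By the intermediate value theorem, $v^t\in\mathcal M$ for some $t$. If some $\mu_a\ge2$, then Lemma 2.2 with $R=e^{\delta/2}$ gives $C_{v^t}$ a positive Lyapunov exponent. This contradicts (4.3). ∎

## 7. Counterterms and the end of the proof

The eigenvalues of $\Lambda_{v_0}$ are now at non-negligible mutual distances. By their symmetry they lie exactly on the unit circle; write them as $e(x_a^0)$. Their unit eigenvectors are $J$-orthogonal, with non-negligible $J$-norms. The sign of each $J$-norm is the corresponding $\sigma_a$ in (5.2), by the slope bound in Lemma 4.1(b). Number the eigenvalues so that $\sigma_a=1$ exactly for $a\le m$.

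For $t\in\mathbb C^n$ near $x^0$, put $\Omega(t)=\operatorname{diag}(e(t_a))$. Let $v(t)$ be the potential given by Proposition 6.2 for $\prod(\zeta-e(t_a))$. Normalized eigenvectors diagonalize $\Lambda_{v(t)}$ holomorphically and moderately on a ball of non-negligible radius. They do so $J$-unitarily for real $t$.

**Now fix a small $\kappa$ and one large $q$.** Put $\delta=e^{-\kappa q}$ and $Q_0=\delta^{-4n}$. We use the maximum norm on parameters. On $|t-x^0|<2\delta$ we have holomorphic families with
$$C_{v(t)}^{B(t)}=\Omega(t)e^{f(t)},\qquad\|f(t)\|_s\le Q_0^{-20}.\tag{7.1}$$
For real $t$, the potential $v(t)$ lies in $\mathcal U\cap\mathcal V$, and $B(t)$ is $J$-unitary with $d(B(t))=d$. By (5.2),
$$\Big\|k\alpha-c_0-d\alpha-\sum_{a\le m}(x^0_a-x^0_{a+m})\Big\|_{\mathbb T}\le\delta^2 .\tag{7.2}$$
We may assume that $\delta$ is as small as we wish.

Let $Q_{j+1}$ be the first denominator exceeding $Q_j^4$, and let $P_j\le Q_j^4$ be the denominator preceding it. Put $s_j=s-\sum_{\nu<j}Q_\nu^{-1}\ge s/2$. Consider the conditions
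$$\|P_\nu(x_a-x_b)\|_{\mathbb T}\ge2/Q_\nu\qquad(a\ne b).\tag{$D_\nu$}$$

**Lemma 7.1** (counterterm). *Let $x\in\mathbb R^n$ satisfy $|x-x^0|\le\delta$ and $(D_\nu)$ for all $\nu<j$. On $|y|<Q_j^{-6}$ there are holomorphic $t_j(y)$ and $B_j(y)$ such that*
$$C_{v(t_j(y))}^{B_j(y)}=\Omega(x+y)e^{f_j(y)},\qquad\|f_j(y)\|_{s_j}\le Q_j^{-20}.$$
*For real $y$, $t_j$ is real and $B_j$ is $J$-unitary with $d(B_j)=d$. Uniformly in $x$ and $y$, we have $\|B_j^{\pm1}\|_{s_j}\le e^{o(Q_j)}$ as $j\to\infty$.*

*Proof.* The case $j=0$ is (7.1). To pass from $j$ to $j+1$, put $K=Q_{j+1}/Q_j$. Since $\|P_j\alpha\|_{\mathbb T}<1/Q_{j+1}$, condition $(D_j)$ gives
$$\|x_a-x_b+l\alpha\|_{\mathbb T}\ge(P_jQ_j)^{-1}\ge Q_j^{-5}\qquad(a\ne b,\ |l|\le K).$$
Apply Lemma 2.3, with $R=Q_j^5$, to remove these off-diagonal modes. The result is $\Omega(x+y)e^De^{f'}$. Here $D$ is diagonal of degree at most $K$, with $\|D\|_{s_j}\le2Q_j^{-20}$, and $\|f'\|_{s_{j+1}}\le e^{-K/Q_j}$.

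Solve $Y'(\cdot+\alpha)-Y'=D-\hat D_0$ with $Y'$ diagonal. Since $K<Q_{j+1}$, we have $\|Y'\|_{s_j}\le Q_{j+1}Q_j^{-20}$. Conjugation by $e^{Y'}$ gives $\Omega(x+y)e^{\hat D_0}e^{f_{j+1}}$, where
$$\|f_{j+1}\|_{s_{j+1}}\le\exp\big(2Q_{j+1}Q_j^{-20}-Q_{j+1}Q_j^{-2}\big)\le\exp\big(-\tfrac12Q_{j+1}^{1/2}\big)\le Q_{j+1}^{-20}.$$
Take $y'=y+\hat D_0(y)/2\pi i$ as the new parameter. By Cauchy's estimate and the contraction principle, this change is invertible on $|y'|<Q_j^{-6}/4$. Its inverse preserves reality.

The new conjugacies are exponentials, so they do not change $d$. They increase $\log\|B_j^{\pm1}\|$ by at most $Q_{j+1}/Q_j$, and $\sum_{\nu<j}Q_{\nu+1}/Q_\nu=o(Q_j)$. ∎

**Lemma 7.2** (choice of resonances). *For all large $j$ there are $x$ as in Lemma 7.1 and integers $n_1,\dots,n_m=o(Q_j)$ such that*

- *$x_a-x_{a+m}\equiv n_a\alpha$ for $a\le m$;*
- *$\|x_a-x_b+l\alpha\|_{\mathbb T}\ge Q_j^{-5}$ whenever $m\nmid a-b$ and $|l|\le Q_j$.*

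*If $m\ge2$ and $c_0\equiv k_0\alpha$, we can also require $\sum n_a=k-k_0-d$.*

*Proof.* Put $K=\lfloor Q_j/\sqrt{Q_{j-1}}\rfloor$. Choose $x_{m+1},\dots,x_{2m}\in\mathbb T$ and $n_1,\dots,n_m\in\{1,\dots,K\}$ uniformly and independently. For the last assertion, instead define $n_m=k-k_0-d-\sum_{a<m}n_a$. Set $x_a=x_{a+m}+n_a\alpha$ for $a\le m$.

For large $j$, the probability that $x$ is within $\delta$ of $x^0$ in $\mathbb T^n$ is at least $\frac12(\delta/n)^n$. This follows from equidistribution, together with (7.2) in the constrained case.

If $m\nmid a-b$, then $x_a-x_b$ is uniformly distributed. It violates $(D_\nu)$ with probability $4/Q_\nu$. It violates the second listed condition with probability $O(Q_j^{-4})$.

Next consider a pair $(a,a+m)$. After conditioning on suitable other variables, $n_a$ is uniform on $K$ consecutive integers. For the constrained $n_m$, this uses $m\ge2$. The progression $n_aP_\nu\alpha$ has step between $1/(2Q_{\nu+1})$ and $1/Q_{\nu+1}$. So it visits an arc of length $4/Q_\nu$ at most
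$$(K/Q_{\nu+1}+2)(8Q_{\nu+1}/Q_\nu+1)$$
times. Since $Q_{\nu+1}/K\le2\sqrt{Q_\nu}$ for $\nu<j$, the pair violates $(D_\nu)$ with probability at most $45\,Q_\nu^{-1/2}$.

The total probability of a violation is $O(Q_0^{-1/2})=O(\delta^{2n})$. This is less than $\frac12(\delta/n)^n$. ∎

**Proof of Theorem 1 in the supercritical case.** We now let the sequence $Q=Q_j$ play the role of $q$ in Section 2. Take $x$ from Lemma 7.2 and apply Lemma 7.1.

For real $|y|\le Q^{-7}$, use Lemma 2.3 to remove all modes with $|l|\le Q/4$ except
$$(b,b,0)\ \ (b\le 2m),\qquad(a,a+m,n_a),\ \ (a+m,a,-n_a)\ \ (a\le m).$$
The divisors are at least $Q^{-5}$, by Lemma 7.2 and the bound $\|l\alpha\|_{\mathbb T}>1/(2Q)$ for $0<|l|<Q$. The modes $|l|>Q/4$ are negligible. Then conjugate by
$$\operatorname{diag}(e(n_1\theta),\dots,e(n_m\theta),1,\dots,1).$$

The total conjugacy $B'$ is $J$-unitary, $B'^{\pm1}$ is moderate, and $d(B')=d+\sum n_a$. With $v=v(t_j(y))$, and grouping the coordinates in pairs $(a,a+m)$, we have
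$$C_v^{B'}\approx\Lambda'=\bigoplus_{a\le m}e(x_{a+m})M_a,\qquad M_a=\begin{pmatrix}e(y_a)&0\\0&e(y_{a+m})\end{pmatrix}e^{F_a(y)}.$$
Here $F_a(y)\in\mathfrak u(1,1)$ is continuous in $y$ and is $O(Q^{-20})$.

By Brouwer's theorem, choose $y$ to cancel the arguments of the diagonal entries of all the $e^{F_a(y)}$. Each $M_a\in\mathrm U(1,1)$ then has positive diagonal, so
$$M_a=\begin{pmatrix}\sqrt{1+|\beta_a|^2}&\beta_a\\ \bar\beta_a&\sqrt{1+|\beta_a|^2}\end{pmatrix},\qquad\beta_a=O(Q^{-20}).$$
If some $\beta_a$ were negligible, $\Lambda'$ would have an eigenspace of dimension at least two over $\mathbb K$. Lemma 6.1 rules this out. So the spectrum of $\Lambda'$ is at non-negligible distance from the unit circle.

By Lemma 2.2, $C_v^{B'}$ is homotopic to $\Lambda'$ through hyperbolic $J$-unitary cocycles. By Lemma 4.1 and Proposition 4.2(3), the potential $v\in\mathcal U\cap\mathcal V$ is gapped, and
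$$N(v)\equiv c_0+\Big(d+\sum_an_a\Big)\alpha .\tag{7.3}$$

Run this construction first without a constraint on $\sum n_a$. It produces a gapped potential in $\mathcal V$, so $c_0\equiv k_0\alpha$. Lemmas 5.2(b) and 6.3 then force $m\ge2$.

We may therefore run it again with $\sum n_a=k-k_0-d$. By (7.3), the resulting gapped potential has $N(v)=\{k\alpha\}$, so it lies in $\mathcal M$. This contradicts (H) and proves Theorem 1. ∎
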